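\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{Fact}{Fact}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\PP{\mathbb P}\def\F{\mathbb F}
\def\OO{\mathcal O}\def\g{\mathfrak g}\def\h{\mathfrak h}\def\kk{\mathfrak k}
\def\GL{\textup{GL}}\def\GSp{\textup{GSp}}\def\Sym{\textup{Sym}}
\def\red{\textup{red}}\def\ad{\textup{ad}}\def\an{\textup{an}}
\def\Lie{\textup{Lie}}\def\gr{\textup{gr}}\def\Fl{\textup{Fl}}

\begin{document}
\title{A $p$-adic moving lemma for the special subvarieties of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf ABSTRACT.}
Let $S$ be a Shimura variety, not necessarily of abelian type, let $E$ be its reflex field, and let $v$ be a place of $E$ above a prime $p$. Over $\mathbb C$, a very general complete intersection in $S$ meets every special subvariety in at most the expected dimension, but the countability argument behind this gives nothing over $\overline\Q$. We construct a projective integral model at $v$ of the Baily--Borel compactification in which the special subvarieties of $S$ have only finitely many reductions. We deduce that, in each codimension, all complete intersections of automorphic forms over $E$ taken from suitable congruence classes modulo $v$ meet every special subvariety in at most the expected dimension. For $g\geq 3$ we obtain a family of $g$-dimensional abelian varieties of maximal variation over a smooth projective $\Q$-variety of dimension $g-2$ in which {\it every} fiber over $\overline\Q$ has open adelic Galois image in $\GSp_{2g}$. This dimension is optimal. For $g\neq 5$ even the inertia group at $p$ has open $p$-adic image at every point. The proofs algebraize the Hodge--Tate period map modulo $p$ by means of a semiampleness theorem in mixed characteristic.

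\bigskip\noindent
{\bf KEY WORDS:} abelian scheme, Galois representation, Hodge locus, Hodge--Tate period, integral model, Shimura variety, special subvariety.

\bigskip\noindent
{\bf MSC 2020:} 11F80, 11G10, 11G18, 14G22, 14G35, 14K10

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $S$ be a Shimura variety of dimension $d$. We say that a closed subvariety $V\subset S$ of pure codimension $r$ is {\it in general position} if
$$\dim(V\cap Z)\leq \dim Z-r$$
for every special subvariety $Z\subset S$. When the right-hand side is negative, this means that $V\cap Z$ is empty. There are countably many $Z$, so over $\mathbb C$ a very general complete intersection is in general position. We answer the following question: {\it do subvarieties in general position exist over number fields?} A first test case asks for a complete curve in $\mathcal A_3$, defined over $\overline\Q$, all of whose points are simple abelian varieties. The parameters to be excluded lie on countably many hypersurfaces defined over $\overline\Q$, and these could a priori contain all algebraic parameters.

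For $r=d$ one asks for Hodge generic algebraic points. These are provided by Hilbert irreducibility, following Serre, Noot and Andr\'e \cite{Se,No,An}. Maulik and Poonen \cite{MP} introduced a $p$-adic approach for N\'eron--Severi groups and endomorphism rings, and Baldi, Binyamini and Urbanik \cite{BBU} recently treated all variations of Hodge structure of geometric origin. For $r<d$ the variety $V$ has points of unbounded degree and unbounded ramification, and all of them must be controlled at once.

The Zilber--Pink conjecture predicts that an arbitrary $V$ has finitely many maximal atypical intersections, whereas general position asks that it have none. For recent progress on the conjecture we refer to \cite{KT} (varieties that are, in a strong sense, not defined over $\overline\Q$), \cite{Pa} (curves in $Y(1)^3$) and \cite{BBDU} (a statistical version in $\mathcal A_g$). An effective version for mixed Shimura varieties has been announced in \cite{OA}, which we have not been able to consult. We use none of these results. One may expect the mixed conjecture to yield the bare existence of subvarieties in general position, by specialization in a family. Its statement, however, does not concern reductions, $p$-adic distances or inertia groups, which are the subject of the theorems below.

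\subsection{Strategy}

We make the countable family of special subvarieties finite by reducing it modulo $p$. The usual integral models are of no use for this. For instance, every ordinary point of $\mathcal A_g(\overline\F_p)$ is the reduction of a special point. We use instead a model built from Hodge--Tate periods, which are invariant under prime to $p$ Hecke correspondences. There are two steps.

\medskip\noindent
{\bf 1.} The period of a point on an $m$-dimensional special subvariety lies on a projective variety of dimension at most $m$ and of bounded degree, defined over a fixed finite extension of $\Q_p$. Such varieties have finitely many reductions.

\smallskip\noindent
{\bf 2.} Up to a finite map, the reduction of the period is the reduction of a finite algebraic morphism defined by automorphic forms.

\medskip
For Shimura varieties of Hodge type, Step 2 is a variant of Scholze's construction of fake Hasse invariants and ample formal models \cite{Sc}, which rests on perfectoidness at infinite level. To reach all Shimura varieties we use the logarithmic Riemann--Hilbert correspondence of Diao, Lan, Liu and Zhu \cite{DLLZ2}, as is done in \cite{BP,RC}, together with Witaszek's semiampleness theorem \cite{Wi}.

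\subsection{Results}

Precise statements are given in Subsection \ref{S23}.

First, we carry out Step 2 for every Shimura variety, level and prime (Theorem \ref{T1}).

Second, we obtain a model in which all special subvarieties of dimension at most $m$ reduce into one closed set of dimension at most $m$ (Theorem \ref{T2}). In particular, the set of all special points has finite reduction.

Third, we answer the question above affirmatively, over the reflex field and in every codimension (Theorem \ref{T3}). General position is guaranteed by a congruence condition at one place. Moreover, $V$ stays at a fixed positive $p$-adic distance from all the special subvarieties that it is expected to miss.

Fourth, we construct complete families of abelian varieties over $\Q$, of the largest possible dimension, in which no fiber has a small Galois image (Theorem \ref{T4} and Corollary \ref{C1}).

\subsection{Open problems}

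We leave the following questions unanswered.

\smallskip
{\bf (a)} Does Theorem \ref{T4} (c) hold in the one excluded case $(g,t)=(5,3)$?

\smallskip
{\bf (b)} How large must the weight in Theorem \ref{T3} be?

\smallskip
{\bf (c)} Is there an analogue of Theorem \ref{T3} for complete intersections inside a non-special subvariety, such as the Torelli locus?

\subsection{Plan of the paper}

Section \ref{S2} contains the definitions and the statements, and Section \ref{S3} contains their proofs. Section \ref{S4} proves three auxiliary results in which Shimura varieties play no role. It can be read independently of Section \ref{S3}.

\section{Main concepts and results}\label{S2}

\subsection{Models and reductions}\label{S21}

Let $(G,\mathcal D)$ be a Shimura datum with reflex field $E$ and with $d:=\dim\mathcal D\geq 1$. Let $K\subset G(\mathbb A_f)$ be a compact open subgroup, let $S$ be the canonical model over $E$ at level $K$, and let $S^*$ be its Baily--Borel compactification. Fix a neat open normal subgroup $K'=K'^pK'_p$ of $K$. Let $S'\subset S'^*$ be the corresponding varieties and put $\Delta:=K/K'$, so that $S^*=S'^*/\Delta$.

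There is a $\Delta$-equivariant ample line bundle $\omega$ on $S'^*$ whose pullback to a smooth toroidal compactification is the log canonical bundle (\cite{Mu}, Prop. 3.4; see \cite{Pi} for the models over $E$). For sufficiently divisible $w$, the power $\omega^w$ descends to an ample line bundle on $S^*$, denoted in the same way.

Fix a place $v$ of $E$ above a prime $p$. Let $F:=E_v$, with ring of integers $O$, uniformizer $\varpi$ and residue field $k$. Let $C$ be the completion of an algebraic closure $\overline F$, and fix an $E$-embedding $\overline\Q\to\overline F$. Special subvarieties are geometrically irreducible and defined over $\overline\Q$, and we view them over $\overline F$.

\begin{df}
A {\it model} of $S^*$ is a flat projective $O$-scheme $\mathcal S$ with generic fiber $S^*_F$. It defines a map $\red:S^*(\overline F)\to\mathcal S(\overline k)$. The {\it reduction} of a locally closed subvariety $W\subset S^*_{\overline F}$ is the set $\red(W(\overline F))$.
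\end{df}

The map $\red$ is locally constant for the $p$-adic topology, so $W$ and its Zariski closure have the same reduction. If $W$ is irreducible, this reduction is the set of $\overline k$-points of the special fiber of the closure of $W$ in the model. It is therefore closed and of pure dimension $\dim W$.

\subsection{Hodge--Tate lines and period dimension}\label{S22}

Let $\g:=\Lie(G^{\ad})\otimes\Q_p$. Choose a $K$-stable $\Z_p$-lattice $R\subset\bigwedge^d\g$ and let $n+1$ be its rank. It defines a $\Delta$-equivariant $\Z_p$-local system $\mathbb L$ on $S'$.

Let $x\in S(\overline F)$ and lift it to a point of $S'$ over a finite extension $L$ of $F$. The tower of Shimura varieties gives a representation
$$\rho_x:\textup{Gal}(\overline F/L)\to G^{\ad}(\Q_p),$$
well defined up to conjugation by $K$ and restriction to open subgroups. By \cite{LZ,DLLZ2} (see Fact \ref{F1}) it is de Rham, and its Hodge--Tate decomposition has the form
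\begin{equation}\label{E1}
\g\otimes C=\g^{-1}\oplus\g^0\oplus\g^1,\qquad \dim\g^{-1}=\dim\g^1=d,
\end{equation}
where $\g^i$ is a sum of copies of $C(i)$. The decomposition is compatible with tensor operations. Hence it is defined by a cocharacter of $H_{x,C}$, where $H_x$ is the identity component of the Zariski closure of the image of $\rho_x$. Put $\h_x:=\Lie(H_x)$.

\begin{df}
The {\it Hodge--Tate line} of $x$ is the line $y(x):=\bigwedge^d\g^1$ in $R\otimes C$. The {\it period dimension} of $x$ is $m(x):=\dim_C\big((\h_x\otimes C)\cap\g^{-1}\big)$.
\end{df}

A basis of $R$ makes $y(x)$ a point of $\PP^n(C)$. Its reduction $\overline y(x)\in\PP^n(\overline k)$ is well defined up to $\GL_{n+1}(\F_p)$. Choose homogeneous polynomials $f_0,\ldots,f_n\in\Z_p[T_0,\ldots,T_n]$ of a common degree $a\geq1$ whose reductions are $\GL_{n+1}(\F_p)$-invariant and have no common zero in $\PP^n$. Lifts of suitable powers of the Dickson invariants will do. For $N\geq 1$ we get a finite morphism
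$$\varphi_N:=(\overline f_0^{\,N}:\cdots:\overline f_n^{\,N}):\PP^n_k\to\PP^n_k,$$
and the point $\varphi_N(\overline y(x))$ depends only on $x$.

\subsection{Main results}\label{S23}

\subsubsection{The model}

\begin{thm}\label{T1}
There exist integers $N,w_0\geq 1$ and a finite morphism $\Phi:S^*_F\to\PP^n_F$ with $\Phi^*\OO(1)\simeq\omega^{w_0}$ such that, for all $x\in S(\overline F)$, the point $\Phi(x)$ reduces to $\varphi_N(\overline y(x))$.
\end{thm}

\begin{thm}\label{T2}
There exist a model $\mathcal S$ of $S^*$ and closed subsets $\Sigma_0\subset\cdots\subset\Sigma_d$ of $\mathcal S_k$, with $\dim\Sigma_m\leq m$, that have the following properties.

\smallskip
{\bf (a)} If $x\in S(\overline F)$ and $m(x)\leq m$, then $\red(x)\in\Sigma_m$.

\smallskip
{\bf (b)} Each special subvariety of dimension $m$ reduces onto a union of geometric irreducible components of $\Sigma_m$. In particular, the special subvarieties of $S$ have only finitely many reductions in $\mathcal S$.
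\end{thm}

\subsubsection{Subvarieties in general position}

\begin{thm}\label{T3}
There exist an integer $w\geq 1$, an $\OO_E$-lattice $\mathcal M\subset H^0(S^*,\omega^w)$ and classes $\overline u_1,\ldots,\overline u_d\in\mathcal M/v\mathcal M$ with the following property. Let $1\leq r\leq d$, let $u_1,\ldots,u_r\in\mathcal M$ be arbitrary lifts of $\overline u_1,\ldots,\overline u_r$, and let $V\subset S$ be their common zero locus. Then:

\smallskip
{\bf (a)} $V$ is non-empty, of pure codimension $r$, and in general position.

\smallskip
{\bf (b)} In $\mathcal S$, the reduction of $V$ is disjoint from the reduction of every special subvariety of dimension less than $r$.

\smallskip
{\bf (c)} We have $m(x)\geq r$ for all $x\in V(\overline F)$.
\end{thm}

\begin{rem}
The tuples $(u_1,\ldots,u_r)$ allowed in Theorem \ref{T3} form a positive proportion of $\mathcal M^r$. In particular they are Zariski dense, so the classical Bertini theorems apply to a general one of them.
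\end{rem}

\subsubsection{Families of abelian varieties}

\begin{thm}\label{T4}
Let $g\geq 3$, let $1\leq t\leq g-2$, and let $p$ be a prime. There exist a smooth projective geometrically connected variety $V$ of dimension $t$ over $\Q$ and a principally polarized abelian scheme $A\to V$ of relative dimension $g$, with finite classifying morphism $V\to\mathcal A_g$, that have the following properties.

\smallskip
{\bf (a)} For every $x\in V(\overline\Q)$, the image of the adelic Galois representation of $A_x$ is open in $\GSp_{2g}(\widehat\Z)$. Every complex fiber has Mumford--Tate group $\GSp_{2g}$.

\smallskip
{\bf (b)} For every $x\in V(\overline\Q_p)$, the fiber $A_x$ has potentially good reduction. If $t\leq g/2$, this reduction is supersingular.

\smallskip
{\bf (c)} If $(g,t)\neq(5,3)$, then for every $x\in V(\overline\Q_p)$ the inertia group acts on $T_p(A_x)$ through an open subgroup of $\GSp_{2g}(\Z_p)$.
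\end{thm}

\begin{rem}
The bound $t\leq g-2$ is optimal. Indeed, a Hodge generic subvariety of $\mathcal A_g$ of dimension at least $g-1$ meets a Hecke translate of $\mathcal A_1\times\mathcal A_{g-1}$ (see \cite{KU} and \cite{BBDU}, Thm. 1.3).
\end{rem}

\begin{cor}\label{C1}
In the situation of Theorem \ref{T4} (c), let $D\geq1$. The index of the $p$-adic Galois image of $A_x$ in $\GSp_{2g}(\Z_p)$ is bounded as $x$ ranges over all points of $V$ of degree at most $D$ over $\Q_p$, or over $\Q$.
\end{cor}

For bases of dimension one over number fields, and outside a finite set of points, such bounds are due to Cadoret and Tamagawa \cite{CT}.

\section{Proofs of the main results}\label{S3}

\subsection{The morphism $\Phi$}

Let $X$ be a smooth projective toroidal compactification of $S'_F$ with normal crossings boundary, viewed as a log adic space. We need the following result (\cite{DLLZ2}, Thms. 3.2.12 and 5.3.1; see \cite{RC}, Sects. 2.2 and 4 for the filtration).

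\begin{Fact}\label{F1}
The $p$-adic local system attached to a representation of $G^{\ad}$ extends to the Kummer \'etale site of $X$. It is de Rham, with unipotent monodromy along the boundary. Its filtered log connection $\mathcal F$ is geometrically isomorphic to the canonical extension of the corresponding automorphic bundle. On the pro-Kummer \'etale site, its tensor product with $\widehat\OO$ has an increasing filtration whose $j$-th graded piece is $\gr^j(\mathcal F)\otimes\widehat\OO(-j)$.
\end{Fact}

\noindent{\it Proof of Theorem \ref{T1}.}
For the adjoint representation, $\gr^{-1}(\mathcal F)$ is geometrically the logarithmic tangent bundle. So for $\mathbb L$ the lowest graded piece is $\gr^{-d}(\mathcal F)\simeq\omega^{-1}$. As $X$ is proper, such an isomorphism exists over $F$ by Hilbert's Theorem 90. The first step of the filtration is thus a locally split injection $\omega^{-1}\otimes\widehat\OO(d)\to\mathbb L\otimes\widehat\OO$. Dualizing and twisting, we get a surjection
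$$\theta:\mathbb M\otimes\widehat\OO\to\omega\otimes\widehat\OO,\qquad \mathbb M:=\mathbb L^\vee(d).$$
Let $x'\in S'(\overline F)$ lie over $x\in S(\overline F)$. The fiber of $\theta$ at $x'$ is Galois equivariant, and $y(x)$ is the only line in $R\otimes C$ isomorphic to $C(d)$. So the images under $\theta$ of a basis of $\mathbb M_{x'}$ are homogeneous coordinates of $y(x)$.

The bundle $\omega$ is semiample on $X$. Proposition \ref{P1} gives $N'\geq 1$ and sections $s'_0,\ldots,s'_n$ of $\omega^{aN'}$ without common zero. They come from $S'^*_F$, since $X\to S'^*_F$ is proper and birational with normal target. The morphism $\Phi':S'^*_F\to\PP^n_F$ that they define sends $x'$ to a point with reduction $\varphi_{N'}(\overline y(x))$.

Hence the reduction of $\Phi'(\gamma z)$ is independent of $\gamma\in\Delta$ for $z\in S'(\overline F)$. By $p$-adic density the same holds for all $z\in S'^*(\overline F)$. It follows that the $\Delta$-invariant sections $s_i:=\prod_{\gamma\in\Delta}\gamma^*s_i'$ have no common zero, and that $(s_0(x'):\cdots:s_n(x'))$ reduces to $\varphi_{N'|\Delta|}(\overline y(x))$. A common power of the $s_i$ descends to $S^*_F$ and defines $\Phi$. This morphism is finite because $\Phi^*\OO(1)$ is ample. \qed

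\subsection{Reductions of special subvarieties}

\begin{lemma}\label{L1}
If $Z\subset S$ is special and $x\in Z(\overline F)$, then $m(x)\leq\dim Z$.
\end{lemma}

\noindent{\it Proof.}
The variety $Z$ is a component of a Hecke translate of the image of the Shimura variety of a subdatum $(M,\mathcal D_M)$, with $\dim Z=\dim\mathcal D_M$. The corresponding map of towers is defined over a number field. So, after conjugation in $G^{\ad}(\Q_p)$ and restriction to an open subgroup, $\rho_x$ comes from a point of the tower of $M$. Then $\h_x$ lies in the image $\mathfrak m$ of $\Lie(M)\otimes\Q_p$ in $\g$. The Galois module $\mathfrak m$ is the sum of its center, on which the action is trivial, and of $\Lie(M^{\ad})\otimes\Q_p$. By Equation (\ref{E1}) for $(M,\mathcal D_M)$, the multiplicity of $C(-1)$ in $\mathfrak m\otimes C$ is $\dim\mathcal D_M$. \qed

\medskip\noindent{\it Proof of Theorem \ref{T2}.}
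Let $\mathcal S$ be the normalization of $\PP^n_O$ in $S^*_F$ with respect to $\Phi$. As $O$ is excellent, $\mathcal S$ is finite over $\PP^n_O$, so it is a model of $S^*$. We still write $\Phi:\mathcal S\to\PP^n_O$. With $Y_m\subset\PP^n_k$ as in Proposition \ref{P2}, put
$$\Sigma_m:=\Phi^{-1}(\varphi_N(Y_m)).$$
Both morphisms are finite, so $\Sigma_m$ is closed and of dimension at most $m$.

Let $m(x)\leq m$. The line $y(x)$ is the highest weight space of the Hodge--Tate cocharacter on $R\otimes C$. Proposition \ref{P2}, applied to the image of $H_x$ in $\GL(R\otimes\Q_p)$, gives $\overline y(x)\in Y_m$. By Theorem \ref{T1} we get $\red(x)\in\Sigma_m$, which is part (a).

Let $Z$ be special of dimension $m$. By Lemma \ref{L1} and part (a), its reduction lies in $\Sigma_m$. This reduction is closed and of pure dimension $m\geq\dim\Sigma_m$, which gives part (b). \qed

\subsection{Complete intersections}\label{S33}

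\noindent{\it Proof of Theorem \ref{T3}.}
Let $\mathcal C$ be any finite collection of closed subsets of $\mathcal S_k$ that contains $\mathcal S_k$, the sets $\Sigma_m$, and the reduction of the boundary $S^*\setminus S$. The line bundle $\mathcal L:=\Phi^*\OO(1)$ is ample on $\mathcal S$. By graded prime avoidance we can choose, one after the other, sections $\overline u_1,\ldots,\overline u_d$ of positive powers of $\mathcal L$ on $\mathcal S_k$ such that
\begin{equation}\label{E2}
\dim\big(\Sigma\cap\{\overline u_1=\cdots=\overline u_r=0\}\big)\leq\dim\Sigma-r
\end{equation}
for all $\Sigma\in\mathcal C$ and all $r$. After raising them to powers, we may assume that they are sections of one very ample bundle $\mathcal L^b$ with $H^1(\mathcal S,\mathcal L^b)=0$. Put $w:=bw_0$ and choose $\mathcal M$ with $\mathcal M\otimes_{\OO_E}O=H^0(\mathcal S,\mathcal L^b)$. Then $\mathcal M/v\mathcal M=H^0(\mathcal S_k,\mathcal L^b)$.

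Let $V^*\subset S^*$ be the zero locus of lifts $u_1,\ldots,u_r$. It is non-empty, its components have dimension at least $d-r$, and its reduction lies in the zero locus of $\overline u_1,\ldots,\overline u_r$. Reduction preserves dimension. So Inequality (\ref{E2}), applied to $\mathcal S_k$ and to the boundary, shows that $V^*$ has pure dimension $d-r$ and has no component in the boundary. If $Z$ is special of dimension $m$, then $V\cap Z$ reduces into $\Sigma_m$, so $\dim(V\cap Z)\leq m-r$. This proves part (a).

For $m<r$, Inequality (\ref{E2}) says that the reduction of $V^*$ misses $\Sigma_m$. Parts (b) and (c) now follow from Theorem \ref{T2}. \qed

\subsection{The Siegel case}

In this subsection $S$ classifies principally polarized abelian varieties $A$ of dimension $g$ with a symplectic isomorphism $A[3]\simeq(\Z/3\Z)^g\times\mu_3^g$. This is a fine moduli scheme, smooth and geometrically connected over $E=\Q$. Its dimension is $d=g(g+1)/2$, and its boundary in $S^*$ has codimension $g$.

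For $x\in S(\overline\Q_p)$ write $\Lambda:=V_p(A_x)\otimes C=\Lambda^0\oplus\Lambda^1$, with $\Lambda^i\simeq C(i)^g$. The Lagrangian $\Lambda^1$ is a point of the Lagrangian Grassmannian $\Fl$, and $y(x)$ is its image under a $\GSp_{2g}$-equivariant morphism $\Fl\to\PP^n$ over $\Q_p$.

For a symmetric Newton polygon $b$ with slopes $\lambda_1\geq\cdots\geq\lambda_{2g}$ put
$$c(b):=\sum_{i=1}^g2(g-i+1)(\lambda_i-\tfrac12).$$
This is the number usually written $\langle2\rho,\nu_b\rangle$, and it increases with $b$. Its terms are non-negative, so Chebyshev's sum inequality gives
\begin{equation}\label{E3}
c(b)\geq(2g-h+1)\sum_{i=1}^h(\lambda_i-\tfrac12)\qquad(1\leq h\leq g).
\end{equation}
We use the following result of Caraiani and Scholze (\cite{CS}, Sects. 3 and 4.2).

\begin{Fact}\label{F2}
The adic space $\Fl$ is a disjoint union of strata $\Fl^b$, each stable under generization, and $\bigcup_{b'\geq b}\Fl^{b'}$ is closed for every $b$. At a rank one point of $\Fl^b$, the residue field of the valuation has transcendence degree at most $d-c(b)$ over $\F_p$. If $A_x$ has potentially good reduction with Newton polygon $b$, then $\Lambda^1\in\Fl^b$.
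\end{Fact}

\noindent{\it Proof of Theorem \ref{T4}.}
Put $r:=d-t$. The union of the strata $\Fl^b$ with $c(b)>t$ is closed, and specialization to a formal model is a closed map. So this union has a closed image $Y$ in $\PP^n_k$. The generic points of $Y$ come from rank one points, hence $\dim Y<r$.

We add $\Phi^{-1}(\varphi_N(Y))$ to the collection $\mathcal C$ of Subsection \ref{S33} and take general lifts $u_1,\ldots,u_r$. As $t<g$, their zero locus $V$ misses the boundary, so it is projective. It is smooth and geometrically connected by Bertini's theorem. Let $A\to V$ be the restriction of the universal family.

Let $x\in V(\overline\Q_p)$. Let $\kk\subset\mathfrak{gsp}(\Lambda)$ be the Lie algebra, over $C$, of the Zariski closure of the local Galois image. By Theorem \ref{T3} (c), its degree $-1$ part has codimension $\kappa=d-m(x)\leq t\leq g-2$ in that of $\mathfrak{gsp}(\Lambda)$. So Lemma \ref{L2} applies to $\kk$.

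\smallskip
{\it Part (a).} Let $x\in V(\overline\Q)$. The Zariski closure of the global $p$-adic Galois image contains the local one, so Lemma \ref{L2} applies to its Lie algebra too. This group acts semisimply \cite{Fa}. By Lemma \ref{L2} (c) it contains $\textup{Sp}_{2g}$, and it equals $\GSp_{2g}$ because the similitude character is cyclotomic. The $p$-adic image is open in its Zariski closure \cite{Bo}.

By Cadoret's theorem \cite{Ca}, if the $p$-adic image of a fiber of an abelian scheme is open in the generic $p$-adic image, then its adelic image is open in the generic adelic image. We apply this to the universal family over $S$ and get the first assertion. The locus where the Mumford--Tate group is smaller than $\GSp_{2g}$ is a union of subvarieties defined over $\overline\Q$. At an algebraic point of this locus, an open subgroup of the Galois image lies in the smaller group. So $V$ misses this locus.

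\smallskip
{\it Part (b).} A non-trivial toric part in the semistable reduction would give a non-zero $\kk$-stable subspace of $\Lambda^1$, contrary to Lemma \ref{L2} (a). So $A_x$ has potentially good reduction. Let $b$ be its Newton polygon. The reduction of $V$ misses $\Phi^{-1}(\varphi_N(Y))$, so Theorem \ref{T1} and Fact \ref{F2} give
\begin{equation}\label{E4}
c(b)\leq t.
\end{equation}
Suppose $b$ is not supersingular, and let $h$ be the number of slopes greater than $\frac12$. Then the sum in Inequality (\ref{E3}) is at least $\frac12$, so $t\geq(g+1)/2$.

\smallskip
{\it Part (c).} Enlarge the field of definition of $x$ so that $A_x$ has good reduction and the Zariski closure of the Galois image is connected. We claim that $V_p(A_x)$ is irreducible.

Otherwise let $W$ be a proper irreducible subrepresentation. Put $h:=\dim W$ and $e:=\dim(W_C\cap\Lambda^1)$. By Lemma \ref{L2} (a) we have $2e<h$, and $\Lambda$ is not the direct sum of $W_C$ and $W_C^\perp$. So $W\cap W^\perp\neq0$. Hence $W$ is isotropic and $h\leq g$.

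The representation $W$ is crystalline. By weak admissibility and the symmetry of $b$, there are $h$ slopes of $b$ with sum $h-e$. Inequalities (\ref{E3}) and (\ref{E4}) give
$$g-2\geq t\geq\tfrac12(2g-h+1)(h-2e).$$
If $h-2e\geq2$, the right-hand side is at least $g+1$. So $h=2e+1$. The right-hand side is then $g-e$, and therefore $e\geq2$. Lemma \ref{L2} (b) now gives
$$g-2\geq t\geq e(g-h)+\tfrac{e(e+1)}2=g-2+(e-1)(g-h)+\tfrac{(e-1)(e-2)}2.$$
This forces $e=2$, $g=h=5$ and $t=3$, which is excluded. The claim is proved.

Thus $\Lambda$ is semisimple, and $\kk\supset\mathfrak{sp}(\Lambda)$ by Lemma \ref{L2} (c). A linear Lie algebra and its algebraic hull have the same derived algebra, so the Lie algebra of the Galois image contains $\mathfrak{sp}_{2g}$. The Lie algebra $\mathfrak i$ of the inertia image is an ideal in it. By Sen's theorem \cite{Sen}, $\mathfrak i\otimes C$ contains the projection onto $\Lambda^1$ along $\Lambda^0$. This projection is neither central nor in $\mathfrak{sp}(\Lambda)$. Hence $\mathfrak i=\mathfrak{gsp}_{2g}$. \qed

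\medskip\noindent{\it Proof of Corollary \ref{C1}.}
We use Serre's Frattini argument (\cite{Se}, Sect. 10.6). Let $L/\Q_p$ be finite, let $x\in V(L)$, and let $\Gamma$ be the Galois image at $x$. The Frattini subgroup of $\Gamma$ is open, so it contains the principal congruence subgroup of some level $p^j$. For $x'\in V(L)$ close to $x$, the images modulo $p^j$ at $x$ and $x'$ are conjugate, by Krasner's lemma. So a conjugate of the image at $x'$ lies in $\Gamma$ and surjects onto its Frattini quotient, and hence equals $\Gamma$.

The index is therefore locally constant on the compact space $V(L)$, and so it is bounded there. There are finitely many $L$ of degree at most $D$, and a global image contains the local ones. \qed

\section{Required results in $p$-adic geometry and Lie theory}\label{S4}

We keep the notation $F,O,\varpi,k,C$. For a given $n\geq1$, the polynomials $f_i$, their degree $a$ and the morphisms $\varphi_N$ are as in Subsection \ref{S22}.

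\subsection{Algebraization modulo $p$}

We use Witaszek's theorem (\cite{Wi}, Thm. 1.2) in the following form.

\begin{Fact}\label{F3}
A line bundle on a proper $O$-scheme is semiample if its restrictions to the generic fiber and to the special fiber are semiample.
\end{Fact}

\begin{prop}\label{P1}
Let $X$ be a smooth projective $F$-scheme with a normal crossings divisor $D$, and let $\omega$ be a semiample line bundle on $X$. Let $\mathbb M$ be a Kummer \'etale local system of free $\Z_p$-modules of rank $n+1$, and let $\theta:\mathbb M\otimes\widehat\OO\to\omega\otimes\widehat\OO$ be a surjection on the pro-Kummer \'etale site.

Then there exist $N\geq1$ and $s_0,\ldots,s_n\in H^0(X,\omega^{aN})$, without common zero, that have the following property. Let $x\in(X\setminus D)(\overline F)$, let $e_0,\ldots,e_n$ be a basis of $\mathbb M_x$, and let $\overline y$ be the reduction of $(\theta e_0:\cdots:\theta e_n)$. Then $(s_0(x):\cdots:s_n(x))$ reduces to $\varphi_N(\overline y)$.
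\end{prop}

\noindent{\it Proof.}
{\it Step 1: approximation at finite level.}
We can cover $X$ by finitely many log affinoid perfectoid objects $U=\varprojlim U_j$ on which $\omega$ is trivial and $\mathbb M$ has a basis $e$. The ring $\varinjlim\OO(U_j)$ is dense in $\widehat\OO(U)$. For these two facts see \cite{DLLZ1}, Prop. 5.3.12 and Thm. 5.4.3.

The sections $\theta e_i$ generate, so $\max_i|\theta e_i|$ is bounded away from $0$ on $U$. Thus for large $j$ the map $U\to U_j$ is surjective, and there are $\tau_i\in\omega(U_j)$ with $\max_i|\tau_i-\theta e_i|\leq|p|\max_i|\theta e_i|$ on $U$. In this way we obtain finitely many affinoids $U_\alpha$, Kummer \'etale over $X$ and jointly surjective, with generating tuples $\tau_\alpha\in\omega(U_\alpha)^{n+1}$.

Let $C'$ be a complete algebraically closed extension of $F$. Suppose that $u\in U_\alpha(C')$ and $u'\in U_\beta(C')$ have the same image in $X(C')$. The saturated fiber product of two Kummer \'etale maps surjects onto the ordinary one. So $(u,u')$ lifts to the fiber product of the two perfectoid objects. At such a lift the two bases of $\mathbb M$ differ by some $\gamma\in\GL_{n+1}(\Z_p)$. Hence
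$$\max_i\big|(\tau_\beta(u')-\gamma\tau_\alpha(u))_i\big|\leq|p|\max_i|\tau_{\alpha,i}(u)|.$$
It follows that the rule $\max_i\|\tau_{\alpha,i}\|=1$ defines a metric on $\omega$ over the Berkovich space $X^{\an}$. Put $\sigma_{\alpha,i}:=f_i(\tau_\alpha)\in\omega^a(U_\alpha)$. The $\overline f_i$ have no common zero, and $f_i\circ\gamma\equiv f_i$ modulo $p$. So for all $u,u'$ as above we have
\begin{equation}\label{E5}
\max_i\|\sigma_{\alpha,i}(u)\|=1,\qquad\|\sigma_{\alpha,i}(u)-\sigma_{\beta,i}(u')\|\leq|p|.
\end{equation}
It suffices to find $N$ and global sections $s_i$ with $\|s_i-\sigma_{\alpha,i}^N\|<1$ on every $U_\alpha$.

\smallskip
{\it Step 2: local descent to $X$.}
Let $x\in X^{\an}$ and choose a point $u$ of some $U_\alpha$ above it. The extension of completed residue fields $\mathcal H(u)/\mathcal H(x)$ has finite degree $\nu$. Let $b_i\in\omega^{a\nu}\otimes\mathcal H(x)$ be the norm of $\sigma_{\alpha,i}(u)$. It is the product of the values of $\sigma_{\alpha,i}$ at $\nu$ lifts of one geometric point. So (\ref{E5}) gives
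\begin{equation}\label{E6}
\|b_i-\sigma_{\beta,i}^\nu\|<1\quad\textup{for all }i
\end{equation}
at all points above $x$ of all the $U_\beta$.

The residue field of the scheme point underlying $x$ is dense in $\mathcal H(x)$. So we may take the $b_i$ to be sections of $\omega^{a\nu}$ on a Zariski neighborhood. The map $\coprod U_\beta\to X^{\an}$ of compact Hausdorff spaces is closed. Hence (\ref{E6}) persists above a strictly affinoid neighborhood of $x$.

Finitely many such neighborhoods cover $X^{\an}$, and by taking powers we can give them the same $\nu$. We subdivide each of them according to which $b_i$ is largest. The result is a finite cover by strictly affinoid domains $V_\lambda$, with sections $b_{\lambda,i}\in\omega^{a\nu}(V_\lambda)$ that satisfy (\ref{E6}), and with indices $i(\lambda)$ such that $\|b_{\lambda,i(\lambda)}\|=1$ on $V_\lambda$. By compactness there is $\epsilon<1$ such that $\|b_{\lambda,i}-b_{\mu,i}\|\leq\epsilon$ on all $V_\lambda\cap V_\mu$.

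\smallskip
{\it Step 3: a semiample model.}
By Raynaud's theory (\cite{BL}, Sect. 4), there is a flat projective model $\mathcal X$ of $X$ over $O$ for which the $V_\lambda$ are the tubes of the members of an open cover of $\mathcal X_k$. It is obtained from any projective model by an admissible blow-up. We may assume that $\mathcal X$ is normal. Then an analytic function bounded by $1$ on the tube of an open set is a function on the corresponding open part of the formal completion.

Consequently the $b_{\lambda,i(\lambda)}$ are local generators of a formal line bundle, of which all the $b_{\lambda,i}$ are local sections. By formal and rigid GAGA it comes from a line bundle $\mathcal N$ on $\mathcal X$ with generic fiber $\omega^{a\nu}$.

If $\|b\|,\|b'\|\leq1$ and $\|b-b'\|\leq\epsilon$, then $\|b^p-b'^p\|\leq\max(|p|\epsilon,\epsilon^p)$. So for each $c\geq 0$ and all large $j$, the sections $b_{\lambda,i}^{p^j}$ glue to a global section of $\mathcal N^{p^j}/\varpi^{c+1}$. Taking $c=0$, we see that $\mathcal N$ is semiample on $\mathcal X_k$. By Fact \ref{F3} it is semiample on $\mathcal X$. After replacing the $b_{\lambda,i}$ by a common power, we may assume that $\mathcal N=\pi^*\OO(1)$ for a morphism $\pi:\mathcal X\to\PP^q_O$.

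\smallskip
{\it Step 4: lifting.}
The $\varpi$-power torsion of the coherent sheaf $R^1\pi_*\OO_{\mathcal X}$ is killed by some $\varpi^c$. For large $j$, Serre vanishing gives
$$H^1(\mathcal X,\mathcal N^{p^j})=H^0\big(\PP^q_O,(R^1\pi_*\OO_{\mathcal X})(p^j)\big),$$
so the torsion of this module is killed by $\varpi^c$ as well.

Take $j$ so large that, in addition, the $b_{\lambda,i}^{p^j}$ glue modulo $\varpi^{c+1}$. The obstruction to lifting the glued section to $\mathcal X$ is a torsion class $\eta_i\in H^1(\mathcal X,\mathcal N^{p^j})$. The obstruction to lifting its reduction modulo $\varpi$ is $\varpi^c\eta_i=0$. So there are $s_i\in H^0(\mathcal X,\mathcal N^{p^j})$ with $s_i\equiv b_{\lambda,i}^{p^j}$ modulo $\varpi$ for all $\lambda$. By (\ref{E6}) they satisfy $\|s_i-\sigma_{\alpha,i}^N\|<1$ with $N:=\nu p^j$. \qed

\subsection{Orbits of highest weight lines}

The group $H$ in the next statement need not be reductive.

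\begin{prop}\label{P2}
There exist closed subsets $Y_0\subset Y_1\subset\cdots$ of $\PP^n_k$, with $\dim Y_m\leq m$, that have the following property. Let $H\subset\GL_{n+1,\Q_p}$ be a connected algebraic subgroup. Let $\mu$ be a cocharacter of $H_C$ whose highest weight space in $C^{n+1}$ is a line $y$. If the negative weight part of $\Lie(H)\otimes C$ has dimension at most $m$, then $y$ reduces into $Y_m$.
\end{prop}

\noindent{\it Proof.}
Let $T$ be a maximal torus of $H$. The Galois group of its splitting field is a finite subgroup of $\GL_{n+1}(\Z)$, so it embeds in $\GL_{n+1}(\F_3)$. As $\Q_p$ has finitely many extensions of bounded degree, $T$ splits over a finite extension $L$ of $F$ that is independent of $H$.

The cocharacter $\mu$ is $H(C)$-conjugate to a cocharacter $\mu'$ of $T_L$. The highest weight line $y'$ of $\mu'$ is defined over $L$, and $y\in H(C)y'$. Let $\mathfrak u\subset\Lie(H)\otimes L$ be the negative weight part for $\mu'$. It consists of nilpotent matrices and has dimension at most $m$.

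The non-negative weight part stabilizes $y'$. So if $P$ is the stabilizer of $y'$ in $H_L$, then $\exp(\mathfrak u)P$ is dense in $H_L$, as one sees on tangent spaces. Thus $y$ lies on the closure $W$ of the image of the morphism
$$\mathfrak u\to\PP^n_L,\qquad\xi\mapsto\exp(\xi)y'.$$
This morphism is given by polynomials of degree at most $n$. So $W$ is an irreducible $L$-variety of dimension at most $m$ and of degree at most $n^m$.

The special fiber of the closure of $W$ in $\PP^n_{\OO_L}$ is equidimensional, with the same dimension and degree as $W$. Over the finite residue field of $L$, there are only finitely many reduced equidimensional closed subschemes of $\PP^n$ of dimension at most $m$ and degree at most $n^m$. We let $Y_m$ be the image of their union in $\PP^n_k$. \qed

\subsection{Symplectic Lie algebras}

Let $\Lambda=\Lambda^0\oplus\Lambda^1$ be a symplectic space of dimension $2g$ over $C$, graded by two Lagrangians. The degree $-1$ part of $\mathfrak{gsp}(\Lambda)$ is the space of symmetric bilinear forms on $\Lambda^1$, via $\xi\mapsto\langle\xi\,\cdot,\cdot\rangle$.

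\begin{lemma}\label{L2}
Let $\kk$ be the Lie algebra of a connected algebraic subgroup of $\GSp(\Lambda)$ that contains the image of the grading cocharacter. Assume that its degree $-1$ part $\kk^{-1}$ has codimension $\kappa\leq g-2$ in that of $\mathfrak{gsp}(\Lambda)$.

\smallskip
{\bf (a)} Let $0\neq W\neq\Lambda$ be a $\kk$-stable subspace, and put $h:=\dim W$ and $e:=\dim(W\cap\Lambda^1)$. Then $2e<h$. In particular, the $\kk$-module $\Lambda$ is indecomposable.

\smallskip
{\bf (b)} If such a $W$ is isotropic, then $\kappa\geq e(g-h)+e(e+1)/2$.

\smallskip
{\bf (c)} If $\Lambda$ is a semisimple $\kk$-module, then $\kk\supset\mathfrak{sp}(\Lambda)$.
\end{lemma}

\noindent{\it Proof.}
The subspace $W$ is graded. Let $B:=W\cap\Lambda^1$ and let $B'\subset\Lambda^1$ be the annihilator of $W\cap\Lambda^0$. Their dimensions are $e$ and $g-h+e$. Each form in $\kk^{-1}$ vanishes on the product $BB'\subset\Sym^2\Lambda^1$, so $\kappa\geq\dim BB'$.

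Suppose that $2e\geq h$. As $0\neq W\neq\Lambda$, both $B$ and $B'$ are then non-zero. Comparing leading monomials gives $\dim BB'\geq\dim B+\dim B'-1\geq g-1$, a contradiction. The inequality $2e<h$ cannot hold for both summands of a decomposition of $\Lambda$. This proves part (a).

If $W$ is isotropic, then $B\subset B'$, so $\dim BB'=e(e+1)/2+e(g-h)$. This proves part (b).

In part (c), the module $\Lambda$ is irreducible by part (a). We conclude with the classical argument on transvections. Identify $\mathfrak{sp}(\Lambda)$ with $\Sym^2\Lambda$, so that its degree $-1$ part is $\Sym^2\Lambda^0$. Let $\Xi:=\{z\in\Lambda\,|\,z^2\in\kk\}$. The cone of squares in $\Sym^2\Lambda^0$ has dimension $g>\kappa$, so $\Xi$ contains some $z_0\neq0$. The orbit of $z_0$ under the group lies in $\Xi$, is an irreducible variety, and spans $\Lambda$.

Let $U\subset\Xi$ be a linear subspace of maximal dimension, and suppose that $U\neq\Lambda$. Then $U$ and $U^\perp$ are proper subspaces, so the orbit contains a vector $z\notin U\cup U^\perp$. For $u\in U$ with $\langle u,z\rangle\neq0$, the bracket $[u^2,z^2]$ is a non-zero multiple of $uz$. Such vectors $u$ span $U$, so $Uz\subset\kk$. Hence $U+Cz\subset\Xi$, a contradiction. Thus $\Xi=\Lambda$ and $\kk\supset\Sym^2\Lambda$. \qed

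\begin{thebibliography}{DLLZ2}

\bibitem[An]{An} Y. Andr\'e, {\it Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES {\bf 83} (1996).

\bibitem[BBDU]{BBDU} G. Baldi, G. Binyamini, C. Daw, D. Urbanik, {\it On the likelihood of likely intersections}, arXiv:2612.07478.

\bibitem[BBU]{BBU} G. Baldi, G. Binyamini, D. Urbanik, {\it Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem[Bo]{Bo} F. Bogomolov, {\it Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris {\bf 290} (1980).

\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, {\it Formal and rigid geometry I}, Math. Ann. {\bf 295} (1993).

\bibitem[BP]{BP} G. Boxer, V. Pilloni, {\it Higher Coleman theory}, arXiv:2110.10251.

\bibitem[Ca]{Ca} A. Cadoret, {\it An open adelic image theorem for abelian schemes}, Int. Math. Res. Not. (2015).

\bibitem[CT]{CT} A. Cadoret, A. Tamagawa, {\it A uniform open image theorem for $\ell$-adic representations II}, Duke Math. J. {\bf 162} (2013).

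\bibitem[CS]{CS} A. Caraiani, P. Scholze, {\it On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. {\bf 186} (2017).

\bibitem[DLLZ1]{DLLZ1} H. Diao, K.-W. Lan, R. Liu, X. Zhu, {\it Logarithmic adic spaces: some foundational results}, in: $p$-adic Hodge theory, singular varieties, and non-abelian aspects, Springer, 2023.

\bibitem[DLLZ2]{DLLZ2} H. Diao, K.-W. Lan, R. Liu, X. Zhu, {\it Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. {\bf 36} (2023).

\bibitem[Fa]{Fa} G. Faltings, {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983).

\bibitem[KU]{KU} N. Khelifa, D. Urbanik, {\it Existence and density of typical Hodge loci}, preprint, 2023.

\bibitem[KT]{KT} B. Klingler, S. Tayou, {\it The Zilber--Pink conjecture for varieties not defined over $\overline\Q$}, arXiv:2504.00865.

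\bibitem[LZ]{LZ} R. Liu, X. Zhu, {\it Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. {\bf 207} (2017).

\bibitem[MP]{MP} D. Maulik, B. Poonen, {\it N\'eron--Severi groups under specialization}, Duke Math. J. {\bf 161} (2012).

\bibitem[Mu]{Mu} D. Mumford, {\it Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. {\bf 42} (1977).

\bibitem[No]{No} R. Noot, {\it Abelian varieties---Galois representations and properties of ordinary reduction}, Compositio Math. {\bf 97} (1995).

\bibitem[OA]{OA} OpenAI, {\it Effective Zilber--Pink for mixed Shimura varieties}, preprint, December 2026.

\bibitem[Pa]{Pa} G. Papas, {\it The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[Pi]{Pi} R. Pink, {\it Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften {\bf 209} (1990).

\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, {\it Locally analytic completed cohomology}, arXiv:2209.01057.

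\bibitem[Sc]{Sc} P. Scholze, {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. {\bf 182} (2015).

\bibitem[Sen]{Sen} S. Sen, {\it Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. {\bf 97} (1973).

\bibitem[Se]{Se} J.-P. Serre, {\it Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Wi]{Wi} J. Witaszek, {\it Relative semiampleness in mixed characteristic}, arXiv:2106.06088.

\end{thebibliography}
\end{document}
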